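\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\bR{\mathbf R}
\def\bC{\mathbf C}
\def\bQ{\mathbf Q}
\def\bZ{\mathbf Z}
\def\bF{\mathbf F}
\def\bA{\mathbf A}
\def\bH{\mathbf H}
\def\cM{\mathcal M}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\eps{\varepsilon}
\def\bs{\backslash}
\def\vol{\operatorname{vol}}
\def\sys{\operatorname{sys}}
\def\Hess{\operatorname{Hess}}
\def\tr{\operatorname{tr}}
\def\Nrd{\operatorname{Nrd}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\LJ{\mathrm{LJ}}

\begin{document}

\title[Cosystolic expansion of hyperbolic manifolds]
{Cosystolic expansion of real and complex hyperbolic manifolds
derived from spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
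We show that a large enough spectral gap on functions makes the finite covers
of a closed real or complex hyperbolic manifold expand in higher degrees, over
all coefficient groups. As a first application we construct closed real
hyperbolic $5$-manifolds of unbounded volume whose mod $2$ systole in
codimension one is proportional to the volume. As a second, using a theorem of
Bergeron and Clozel, we obtain cosystolic expanders of every dimension from
congruence covers of ball quotients. None of the lattices involved has
property (T).
\end{abstract}

\maketitle

\section*{Introduction}

The work of N.~Linial and R.~Meshulam \cite{LM} and of M.~Gromov \cite{Gr}
extended the notion of an expander graph to cochains of higher degree. A family
of simplicial complexes is a cosystolic expander if two conditions hold
uniformly: a cochain with small coboundary is close to a cocycle, and a cocycle
which is not a coboundary occupies a definite fraction of the simplices. For
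triangulated manifolds the second condition says that the systole in the
complementary dimension is proportional to the volume. Examples of bounded
degree were obtained from affine buildings by Kaufman, Kazhdan and Lubotzky
\cite{KKL} and by Evra and Kaufman \cite{EK}. See \cite{DM,DD} for non-abelian
coefficients, and \cite{OAI} for a recent construction of coboundary expanders.

Gromov asked for natural families of Riemannian manifolds with higher expansion
properties, and locally symmetric spaces are the first candidates. Chapman and
Lubotzky \cite{CL} showed that the mod $2$ systole in codimension one is linear
in the volume when the fundamental group has property $(\tau)$. Bader and Sauer
\cite{BS} derived a waist inequality in codimension two from property (T).
Fr\k aczyk and Lowe \cite{FL} proved that octonionic hyperbolic manifolds have
linear systoles in codimensions one and two and are non-abelian cosystolic
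expanders in degree one; they also obtained waist inequalities in higher rank.
These results do not apply to real or complex hyperbolic manifolds, where there
are families with homologically non-trivial hypersurfaces of negligible relative
volume (see \cite{FL}). To our knowledge it has been open whether any family of
real hyperbolic manifolds has linear mod $2$ systole in codimension one, and
whether negatively curved locally symmetric spaces can be cosystolic expanders
in arbitrarily high degrees. We answer both questions affirmatively.

Our first aim concerns real hyperbolic manifolds. In \S4 we construct covers
$M_p$ of a closed hyperbolic $5$-manifold, of degree $1+p+p^2+p^3$ for large
primes $p$, such that $H_4(M_p;\bZ/2)\ne0$ and
$$
\sys_4(M_p;\bZ/2)\ge\eps\vol(M_p)
$$
with $\eps>0$ independent of $p$. The same lower bound holds for the volume of
every closed minimal hypersurface of $M_p$. The spectral gap needed for this
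lies beyond the exceptional eigenvalue of Burger, Li and Sarnak \cite{BLS}. We
obtain it from the Jacquet--Langlands correspondence, by choosing a level at $p$
for which all the exceptional eigenfunctions are old.

Our second aim is expansion in high degrees. Let $n+1\ge5$ be prime, and
consider the congruence covers $M$ of a quotient of complex hyperbolic $n$-space
defined by a division algebra of degree $n+1$. In \S5 we prove
$$
\operatorname{dist}\bigl(c,Z^j(M;A)\bigr)\le C\,|\delta c|
\qquad\text{for $c\in C^j(M;A)$, $j\le n-4$},
$$
where $|\cdot|$ is the size of the support, together with
$$
\sys_{2n-j}(M;A)\ge\eps\vol(M)\qquad\text{for $1\le j\le n-3$}.
$$
The constants do not depend on $M$ or on the abelian group $A$. Here the
spectral gap is quoted from Bergeron and Clozel \cite{BC}.

Both results come from one criterion, proved in \S3. Its starting point is the
idea of Fr\k aczyk and Lowe of comparing the volume growth of minimal
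submanifolds with the decay of matrix coefficients. We do not use minimal
submanifolds in the proof of expansion, however. In \S2 we construct, on every
subset of small relative volume, a function whose gradient flow contracts all
volumes of low codimension. It is modelled on the natural flow of Connell,
McReynolds and Wang \cite{CMW} on manifolds of infinite volume, which goes back
to the barycenter method of \cite{BCG}. The role of the Patterson--Sullivan
measure is played by a positive supersolution supplied by the spectral gap.

The notions and quoted results are collected in \S1. The last \S6 contains some
consequences and says what is not proved here.

\section{Preliminaries}

\subsection{Notations}
Let $X$ be the real or complex hyperbolic space of real dimension $m$, with
curvature $-1$ or in $[-4,-1]$, respectively. Put $\rho=(m-1)/2$ in the real
case and $\rho=m/2$ in the complex case, so that spheres of radius $r$ have
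volume $O(e^{2\rho r})$. Fix a closed oriented manifold $M_0=\Gamma_0\bs X$ with
a smooth triangulation, and a family $\cM$ of connected finite covers of $M_0$.
For $M\in\cM$ we write $N$ for the degree of the cover and $\cT$ for the lifted
triangulation. Functions on $M$ are identified with their lifts to $X$.

The open $r$-neighborhood of a set $Z$ is denoted by $Z_r$, and $\cH^q$ is the
$q$-dimensional Hausdorff measure. A constant is called {\it uniform} if it does
not depend on $M\in\cM$, on the coefficient group, or on the sets and cochains
considered. We write $C$ for uniform constants, which may change from line to
line. Note that for fixed $r$ the number of simplices within distance $r$ of a
point of $M$ is uniformly bounded.

\subsection{Cochains and systoles}
For an abelian group $A$ let $C^j(M;A)$ be the simplicial cochains of $\cT$,
with $C^{-1}=0$, and let $Z^j(M;A)$ be the cocycles. The weight $|c|$ is the
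number of simplices on which $c$ is non-zero, and
$\operatorname{dist}(c,c')=|c-c'|$. The family $\cM$ is a {\it cosystolic
expander in degree $j$} over $A$ if
$\operatorname{dist}(c,Z^j)\le C|\delta c|$ for all $c\in C^j(M;A)$, and every
$j$-cocycle of weight at most $\eps N$ is a coboundary, with uniform $C$ and
$\eps>0$.

For an arbitrary group $G$, a $1$-cochain $c$ assigns elements of $G$ to
oriented edges, with $c(yx)=c(xy)^{-1}$. We write $c(\alpha)$ for the product
along an edge path $\alpha$. Then $|c|$ is the number of edges with $c\ne1$, and
$|\delta c|$ is the number of triangles $\tau$ with $c(\partial\tau)\ne1$. The
cochain is a cocycle if $|\delta c|=0$. A function $b$ from the vertices to $G$
acts by $(b\cdot c)(xy)=b(x)c(xy)b(y)^{-1}$, and this preserves $|\delta c|$.

The {\it systole} $\sys_q(M;A)$ is the infimum of the $\cH^q$-measures of the
supports of Lipschitz singular $q$-cycles which are non-zero in $H_q(M;A)$. For
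$A=\bZ$ or $\bZ/2$ it is at most the usual systole defined by mass.

\subsection{The spectral condition}\label{spectral}
For $0<s<\rho$ let $E_s(M)$ be the span of the Laplace eigenfunctions on $M$
with eigenvalue less than $\rho^2-s^2$. We say that $\cM$ satisfies {\it
condition $(\mathrm G_s)$} if there is a uniform $L\ge1$ with
\begin{equation}\label{Gs}
\|f\|_\infty^2\le\frac L{\vol(M)}\int_M|f|^2
\qquad\text{for $f\in E_s(M)$, $M\in\cM$}.
\end{equation}
This holds with $L=1$ if $\lambda_1(M)\ge\rho^2-s^2$ for all $M\in\cM$.

For $0\le a<b$ define
$$
S_{[a,b]}f(x)=\int_{\{y\in X:\ a\le d(x,y)\le b\}}f(y)\,dy.
$$
This is a self-adjoint operator on $L^2(M)$. It multiplies an eigenfunction of
eigenvalue $\rho^2-t^2$ by the integral of the spherical function $\varphi_t$
over the shell. For $t\in[0,s]\cup i\bR$ one has
$|\varphi_t(r)|\le\varphi_s(r)\le Ce^{(s-\rho)r}$; see \cite[Chapter IV]{He}.
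Hence, for $R\ge2$ and with $C$ independent of $R$,
\begin{equation}\label{shell}
\|S_{[R-1,R+2]}\|\le Ce^{2\rho R},\qquad
\bigl\|S_{[R-1,R+2]}|_{E_s(M)^\perp}\bigr\|\le Ce^{(\rho+s)R}.
\end{equation}

\subsection{Automorphic representations of $\GL_4$ and its inner forms}
\label{JL}
Let $\bH$ be the Hamilton quaternions, and let $D$ be a central division algebra
of degree $4$ over $\bQ$ with $D\otimes\bR\cong M_2(\bH)$. We write $\times$ for
normalized parabolic induction. The following three results will be used in \S4.

(a) (Badulescu and Renard \cite{BR}) To every irreducible unitary automorphic
representation $\pi$ of $D^\times(\bA)$ corresponds a representation $\Pi$ in
the discrete spectrum of $\GL_4(\bA)$. One has $\Pi_p\cong\pi_p$ when $D$ splits
at $p$, and $\LJ(\Pi_\infty)=\pm\pi_\infty$. Here $\LJ$ is a homomorphism from
the Grothendieck group of $\GL_4(\bR)$ to that of $\GL_2(\bH)$. It kills
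representations induced from a Levi subgroup with a block of odd size. If
$\sigma_1,\sigma_2$ are unitary discrete series of $\GL_2(\bR)$, corresponding to
irreducible unitary representations $\sigma_1',\sigma_2'$ of $\bH^\times$, then
$$
\LJ\bigl(\sigma_1|\det|^{x_1}\times\sigma_2|\det|^{x_2}\bigr)
=\pm\,\sigma_1'\Nrd^{x_1}\times\sigma_2'\Nrd^{x_2}.
$$

(b) (M\oe glin and Waldspurger \cite{MW}) Such a $\Pi$ is cuspidal, or a
character, or a Speh representation attached to a unitary cuspidal
representation $\tau$ of $\GL_2(\bA)$. In the last case $\Pi_p$ is the unique
irreducible quotient of $\tau_p|\det|^{1/2}\times\tau_p|\det|^{-1/2}$.

(c) (Luo, Rudnick and Sarnak \cite{LRS}; at all places, M\"uller and Speh
\cite{MS}) Every local component of a unitary cuspidal representation of
$\GL_r(\bA)$ has the form
$\sigma_1|\det|^{x_1}\times\cdots\times\sigma_l|\det|^{x_l}$, with unitary
discrete series $\sigma_i$ and real $x_i$ such that
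$|x_i|\le\frac12-\frac1{r^2+1}$.

\subsection{Ball quotients defined by division algebras}\label{ball}
Let $n+1$ be an odd prime and $E/F$ a CM extension. Let $B$ be a central
division algebra of degree $n+1$ over $E$ with an involution of the second kind.
Assume that its unitary group is $\mathrm U(n,1)$ at one real place of $F$ and
is compact at the others. Such data exist for every odd prime $n+1$; see
\cite{Cl}. The torsion-free congruence subgroups $\Gamma$ of the special unitary
group are cocompact lattices acting on complex hyperbolic $n$-space $X$.

Base change for these groups is established in \cite[\S10.3]{BC}, without
restriction to cohomological representations. We state the result in the form in
which we use it.

\begin{thm}[Bergeron and Clozel]\label{BCthm}
An irreducible representation of $\mathrm U(n,1)$ in the automorphic spectrum of
this unitary group either is a character, or has as its base change a generic
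unitary representation of $\GL_{n+1}(\bC)$. Consequently, for every $\Gamma$ as
above,
\begin{equation}\label{ballgap}
\lambda_1(\Gamma\bs X)\ge n^2-1.
\end{equation}
\end{thm}

The inequality follows from the first assertion. Indeed, the spherical
representation with eigenvalue $n^2-t^2$, $0<t<n$, has a base change with
exponents $\pm t/2$, and the exponents of a generic unitary representation are
less than $1/2$ in absolute value. Theorem \ref{BCthm} is used only in \S5 and
in the remarks on it in \S6.

\section{Convex functions on sets of small volume}

In this section and the next we assume that $\cM$ satisfies $(\mathrm G_s)$, and
that $k\ge1$ is an integer with
\begin{equation}\label{range}
\rho+s<m-k-1.
\end{equation}
For a linear subspace $P$ of a tangent space, $\tr_P$ denotes the trace of the
restriction of a quadratic form to $P$.

\begin{prop}\label{convex}
There are uniform constants $\eps_0,\gamma,v>0$ with the following property. If
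$\Omega\subset M$ is open and $\vol(\Omega_1)\le\eps_0\vol(M)$, then there is a
smooth function $u$ on $\Omega$ such that
$$
|\nabla u|\le v\qquad\text{and}\qquad\tr_P\Hess u\ge\gamma
$$
for all tangent subspaces $P$ of dimension at least $m-k$.
\end{prop}

We first construct the density from which $u$ will be obtained.

\begin{lemma}\label{super}
Let $R\ge2$, and let $\Omega\subset M$ be a non-empty open set with
$\vol(\Omega_1)\le L^{-1}e^{-2\rho R}\vol(M)$. Then there is a non-negative
$\nu\in L^2(M)$ with $\nu\ge1$ on $\Omega_1$ such that
\begin{equation}\label{superineq}
S_{[R,R+1]}\nu(x)\le Ce^{(\rho+s)R}\,S_{[0,1]}\nu(x)
\qquad\text{for all $x\in\Omega$},
\end{equation}
where $C$ is uniform and independent of $R$.
\end{lemma}

\begin{proof}
Put $W=\Omega_1$ and $Q=1_WS_{[R-1,R+2]}1_W$. Let $P_s$ be the orthogonal
projection onto $E_s(M)$. By \eqref{Gs},
$$
\|1_WP_s\|^2\le L\vol(W)/\vol(M)\le e^{-2\rho R}.
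$$
The shell operator commutes with $P_s$, so \eqref{shell} gives
$\|Q\|\le\Lambda/2$ with $\Lambda=Ce^{(\rho+s)R}$. Define
$$
\nu=\sum_{i\ge0}\Lambda^{-i}Q^i1_W.
$$
Since $Q$ preserves positivity, $\nu\ge1_W$. Moreover $\nu$ vanishes outside
$W$, and $Q\nu\le\Lambda\nu$ almost everywhere.

Let $x\in X$ lie over $\Omega$, and let $d(x,x')<1$. Then $x'$ lies over $W$,
and the shell $[R,R+1]$ about $x$ is contained in the shell $[R-1,R+2]$ about
$x'$. Therefore
$$
S_{[R,R+1]}\nu(x)\le Q\nu(x')\le\Lambda\nu(x')
$$
for almost every such $x'$. Averaging over $x'$ gives \eqref{superineq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
Choose $a$ with $\rho+s<a<m-k-1$, and put $2\gamma=a(m-k-1-a)$. Fix $y\in X$ and
let $h=\cosh d(\cdot,y)$. Then $|\nabla h|\le h$. Since the curvature is at most
$-1$, we also have $\Hess h\ge h\,\langle\cdot,\cdot\rangle$. From
$$
-\Hess h^{-a}=ah^{-a-1}\Hess h-a(a+1)h^{-a-2}\,dh\otimes dh
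$$
we obtain, for $\dim P\ge m-k$,
\begin{equation}\label{kernel}
-\tr_P\Hess h^{-a}\ge a(\dim P-a-1)h^{-a}\ge2\gamma h^{-a}.
\end{equation}

Fix a smooth $\chi:\bR\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. For $R\ge2$ define
$$
\kappa(x,y)=\bigl(\cosh d(x,y)\bigr)^{-a}\chi\bigl(d(x,y)-R\bigr).
$$
On the shell $R\le d(x,y)\le R+1$, the function $\kappa$ and its first two
covariant derivatives in $x$ are bounded by $Ce^{-aR}$, with $C$ independent of
$R$. Let $\nu$ be given by Lemma \ref{super}, and set
$$
F(x)=\int_X\kappa(x,y)\nu(y)\,dy.
$$
This is a smooth function on $M$, and
$F\ge(\cosh1)^{-a}S_{[0,1]}\nu>0$ on $\Omega$. Integrating \eqref{kernel} and
using \eqref{superineq}, we get on $\Omega$
\begin{align*}
-\tr_P\Hess F&\ge2\gamma F-Ce^{-aR}S_{[R,R+1]}\nu
\ge\bigl(2\gamma-Ce^{(\rho+s-a)R}\bigr)F,\\
|\nabla F|&\le aF+Ce^{-aR}S_{[R,R+1]}\nu
\le\bigl(a+Ce^{(\rho+s-a)R}\bigr)F.
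\end{align*}
Now fix $R$ so large that the error terms $Ce^{(\rho+s-a)R}$ are at most
$\min\{\gamma,1\}$, and put $\eps_0=L^{-1}e^{-2\rho R}$. The function
$u=-\log F$ satisfies $\Hess u=-F^{-1}\Hess F+du\otimes du$. Hence it has the
required properties with $v=a+1$.
\end{proof}

\section{Cosystolic inequalities for covers with a spectral gap}

The following is our general criterion.

\begin{thm}\label{main}
Assume $(\mathrm G_s)$ and \eqref{range}. There are uniform constants
$\eps,C>0$ such that the following hold for every $M\in\cM$, every abelian group
$A$ and every group $G$.
\begin{itemize}
\item[(i)] If $0\le j\le k$, $c\in C^j(M;A)$ and $|c|\le\eps N$, then there is
$b\in C^{j-1}(M;A)$ with
$$
|b|\le C|c|,\qquad|c-\delta b|\le C|\delta c|.
$$
\item[(ii)] If $0\le j\le k-1$ and $c\in C^j(M;A)$, then
$\operatorname{dist}(c,Z^j(M;A))\le C|\delta c|$.
\item[(iii)] Let $c$ be a $G$-valued $1$-cochain. If $|c|\le\eps N$, then
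$|b\cdot c|\le C|\delta c|$ for some $b$. If $k\ge2$, then $c$, whatever its
weight, agrees with a cocycle outside at most $C|\delta c|$ edges.
\item[(iv)] If $1\le j\le k$, then $\sys_{m-j}(M;A)\ge\eps\vol(M)$, and every
closed immersed minimal submanifold of codimension $j$ has volume at least
$\eps\vol(M)$.
\end{itemize}
\end{thm}

Taking $\delta c=0$ in (i) shows that cocycles of small weight are coboundaries.
Thus $\cM$ is a cosystolic expander in all degrees $j\le k-1$. For real
hyperbolic manifolds and $k=1$, condition \eqref{range} reads $\rho^2-s^2>m-2$.

The proof rests on two lemmas. The first is a form of the averaging argument of
Federer and Fleming.

\begin{lemma}\label{generic}
Let $0\le j\le k$, and let $Z\subset M$ be compact with $\cH^{m-j}(Z)<\infty$.
There is a diffeomorphism $\psi$ of $M$, isotopic to the identity along paths of
uniformly bounded length, such that $\psi(\tau)\cap Z=\emptyset$ for all
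simplices $\tau$ of dimension less than $j$, and for all but at most
$C\cH^{m-j}(Z)$ simplices of dimension $j$.
\end{lemma}

\begin{proof}
Choose vector fields $Y_1,\dots,Y_l$ on $M_0$ which span every tangent space,
and lift them to $M$. Let $\psi_\theta$ be the time-one flow of
$\sum\theta_iY_i$. Take $\theta$ uniformly at random in a ball about $0$ which
is so small that $\theta\mapsto\psi_\theta(x)$ is a submersion on its closure
for all $x$. By compactness of $M_0$, the maps $\psi_\theta$ are uniformly
Lipschitz, and the law of $\psi_\theta(x)$ has a uniformly bounded density.

Let $U\subset M$ have diameter at most $r$, where $0<r\le1$. An $i$-simplex
$\tau$ is covered by $Cr^{-i}$ balls of radius $r$. If $\psi_\theta(\tau)$ meets
$U$, then the center of one of these balls is moved to within $Cr$ of $U$. So
this event has probability at most $Cr^{m-i}$. Only boundedly many simplices can
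reach $U$. Hence the expected number of $i$-simplices whose image meets $U$ is
at most $Cr^{m-i}$.

Summing over fine coverings of $Z$, we see that the expected number of
$i$-simplices whose image meets $Z$ is at most $C\cH^{m-i}(Z)$. This is zero for
$i<j$. Thus a set of $\theta$ of positive measure has the required properties.
\end{proof}

For a set $S$ of $j$-simplices, let $\cT_S$ be the subcomplex of $\cT$
consisting of the simplices which have no face in $S$.

\begin{lemma}\label{deform}
There are uniform constants $\eps_1,r_1>0$ with the following property. Let
$0\le j\le k$, and let $S$ be a set of at most $\eps_1N$ simplices of dimension
$j$. Then there is a map $\Phi:M\to M$, simplicial from a subdivision of $\cT$
to $\cT$, such that
\begin{itemize}
\item[(a)] $\Phi$ has a $\pi_1(M)$-equivariant lift to $X$ which moves every
point by at most $r_1$;
\item[(b)] $\Phi(\tau)\subset\cT_S$ for all but at most $|S|/2$ of the
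$j$-simplices $\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cT'$ be the barycentric subdivision of $\cT$. Let $Z$ be the full
subcomplex of $\cT'$ spanned by the barycenters of the simplices not in $\cT_S$.
These simplices have dimension at least $j$, so $\dim Z\le m-j$. Moreover $Z$
has at most $C|S|$ simplices, whence $\cH^{m-j}(Z)\le C|S|$. The remaining
vertices of $\cT'$ span the subdivision $\cT_S'$ of $\cT_S$, and their open
stars cover $M\setminus Z$.

Let $T>0$ be a uniform constant to be chosen, and put $\Omega=Z_{vT+1}$. Since
$\vol(\Omega_1)\le C(T)|S|$, Proposition \ref{convex} applies to $\Omega$ if
$\eps_1$ is small enough in terms of $T$. Multiply $-\nabla u$ by a cutoff
function with values in $[0,1]$, compactly supported in $\Omega$ and equal to
$1$ on $Z_{vT+1/2}$. Let $\phi_t$ be the resulting flow on $M$. Its speed is at
most $v$, so the trajectories starting in $Z$ follow $-\nabla u$ up to time $T$.

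Along such a trajectory, the logarithmic derivative of the Jacobian of $\phi_t$
on an $(m-j)$-plane is $-\tr_P\Hess u\le-\gamma$, where $P$ is the image plane.
By the area formula,
$$
\cH^{m-j}(\phi_T(Z))\le Ce^{-\gamma T}|S|.
$$
Apply Lemma \ref{generic} to $\phi_T(Z)$, and put $g=\phi_T^{-1}\circ\psi$. Then
$g(\tau)$ misses $Z$ for all but $Ce^{-\gamma T}|S|$ of the $j$-simplices
$\tau$. Here $C$ does not depend on $T$. We fix $T$ with
$Ce^{-\gamma T}\le1/2$, and then fix $\eps_1$.

Let $Y$ be the union of the $j$-simplices whose images under $g$ miss $Z$. The
compact set $g(Y)$ is covered by the open stars of the vertices of $\cT_S'$.
Hence, on a fine enough subdivision of $\cT$, there is a simplicial
approximation $f$ of $g$, with values in $\cT'$, which sends the vertices lying
in $Y$ to vertices of $\cT_S'$. As $\cT_S'$ is a full subcomplex,
$f(Y)\subset\cT_S'$. Let $\Phi$ be $f$ followed by a simplicial map
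$\cT'\to\cT$ which sends the barycenter of each simplex to one of its vertices.
Then $\Phi(Y)\subset\cT_S$, which gives (b).

For every $x$, the points $\Phi(x)$ and $g(x)$ lie in a common simplex of $\cT$.
So $\Phi$ is homotopic to the identity along paths of uniformly bounded length.
Lifting this homotopy gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We shall use the following fact. A simplicial cycle or an edge loop contained in
a ball of $X$ is null-homologous (in reduced homology) or null-homotopic,
respectively, in the subcomplex formed by the simplices which meet that ball and
their faces. This holds because balls are contractible.

(i) Apply Lemma \ref{deform} to the support $S$ of $c$. The map $\Phi$ induces
a chain map of $\cT$, and $|\Phi^*c|\le|c|/2$ by (b).

There is a chain homotopy $h$ with $\Phi-\mathrm{id}=\partial h+h\partial$ such
that $h\sigma$ is supported within a uniform distance of $\sigma$. To see this,
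work in $X$ and use induction on $\dim\sigma$. By (a), the cycle
$\Phi\sigma-\sigma-h\partial\sigma$ lies in a ball of uniform radius about a
point of $\sigma$, so it has a filling $h\sigma$ near that ball. We choose the
filling for one simplex in each $\pi_1(M)$-orbit and extend equivariantly.

Put $b=-c\circ h$. Then $c-\delta b=\Phi^*c-(\delta c)\circ h$, and therefore
\begin{equation}\label{halve}
|b|\le C_1|c|,\qquad|c-\delta b|\le\tfrac12|c|+C_1|\delta c|
\end{equation}
with a uniform $C_1$. As long as $|c|>4C_1|\delta c|$, replace $c$ by
$c-\delta b$. This does not change $\delta c$, and it multiplies the weight by
at most $3/4$. So the process stops, and the sum of the cochains $b$ has weight
at most $4C_1$ times the original weight of $c$. This proves (i).

(ii) If $|\delta c|>\eps_1N$, then $|c|\le CN\le C\eps_1^{-1}|\delta c|$, and
the zero cocycle will do. Otherwise apply (i) to the $(j+1)$-cocycle $\delta c$.
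We get $\delta c=\delta b$ with $|b|\le C|\delta c|$, and $c-b$ is a cocycle.

(iii) Let $\Phi$ be any map given by Lemma \ref{deform}. It sends each edge $e$
to an edge path, and we put $\Phi^*c(e)=c(\Phi e)$. For each vertex $x$ choose an
edge path $\eta_x$ whose lift joins a lift of $x$ to its image under the lift of
$\Phi$, and stays within a uniform distance of it. Put $b(x)=c(\eta_x)$. For an
edge $e=xy$, the loop $\eta_x\,(\Phi e)\,\eta_y^{-1}e^{-1}$ lifts to a loop in a
ball of uniform radius. Hence
$$
c(e)=(b\cdot\Phi^*c)(e),
$$
unless some triangle $\tau$ with $c(\partial\tau)\ne1$ lies within a uniform
distance of $e$. Thus $c$ and $b\cdot\Phi^*c$ differ on at most $C|\delta c|$
edges.

Suppose $|c|\le\eps_1N$. Take $j=1$, and let $S$ be the support of $c$. Then
$|\Phi^*c|\le|c|/2$, so $|b^{-1}\cdot c|\le|c|/2+C|\delta c|$. Iterating as
in (i) proves the first assertion.

Now let $k\ge2$. As in (ii), we may assume $|\delta c|\le\eps_1N$. Take $j=2$,
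and let $S$ be the set of triangles $\tau$ with $c(\partial\tau)\ne1$. If
$\Phi(\tau)\subset\cT_S$, then the loop $\Phi(\partial\tau)$ is null-homotopic
in $\cT_S$, where $c$ is a cocycle. So $\Phi^*c(\partial\tau)=1$ for such
$\tau$. Consequently $c'=b\cdot\Phi^*c$ satisfies $|\delta c'|\le|\delta c|/2$,
and it differs from $c$ on at most $C|\delta c|$ edges. Repeating this, we reach
a cocycle after changing at most $2C|\delta c|$ edges.

(iv) Let $z$ be a Lipschitz $(m-j)$-cycle with support $Z$, and take $\psi$ from
Lemma \ref{generic}. The cycle $\psi^{-1}z$ is homologous to $z$. It avoids a
subcomplex $Y$ which contains the $(j-1)$-skeleton and all but at most
$C\cH^{m-j}(Z)$ of the $j$-simplices. By the duality
$H_{m-j}(M\setminus Y;A)\cong H^j(M,Y;A)$, the Poincar\'e dual of $[z]$ is
represented by a cocycle of weight at most $C\cH^{m-j}(Z)$. If this is at most
$\eps_1N$, then $[z]=0$ by (i). Since $\vol(M)=N\vol(M_0)$, the bound on the
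systole follows.

Finally, let $\Sigma$ be a closed minimal submanifold of codimension $j$. By the
monotonicity formula, its volume in a ball of fixed radius about any of its
points is uniformly bounded below. A covering argument then gives
$\vol(\Sigma_2)\le C\vol(\Sigma)$. If this were at most $\eps_0\vol(M)$, then
Proposition \ref{convex} with $\Omega=\Sigma_1$ and the first variation formula
would give
$$
0=\int_\Sigma\tr_{T\Sigma}\Hess u\ge\gamma\vol(\Sigma),
$$
which is impossible.
\end{proof}

\section{Linear systoles of real hyperbolic $5$-manifolds}

Let $D$ be the central simple algebra of degree $4$ over $\bQ$ with local
invariants $1/2$ at $\infty$ and $1/4$ at $3$ and $5$, split at all other
primes. It is a division algebra, and $D\otimes\bR\cong M_2(\bH)$. Fix a maximal
order $\cO$, and identify $\cO_p$ with $M_4(\bZ_p)$ for $p\ne3,5$. The group
$$
\Gamma_0=\{g\in\cO:\ \Nrd g=1,\ g\equiv1\bmod4\cO\}
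$$
is a torsion-free cocompact lattice in $\SL_2(\bH)$. It acts freely on the real
hyperbolic $5$-space $X=\SL_2(\bH)/\Sp(2)$.

For a prime $p>64$, let $\Gamma_p\subset\Gamma_0$ be the stabilizer of the line
$\bF_pe_1\subset\bF_p^4$, and put $M_p=\Gamma_p\bs X$. By strong approximation
\cite{PR}, $\Gamma_0$ maps onto $\SL_4(\bF_p)$. So $M_p$ is a cover of
$M_0=\Gamma_0\bs X$ of degree $1+p+p^2+p^3$.

\begin{thm}\label{real}
The closed hyperbolic $5$-manifolds $M_p$ satisfy $H_4(M_p;\bZ/2)\ne0$, and the
conclusions of Theorem \ref{main} hold for them with $k=1$. In particular, there
is $\eps>0$ such that
$$
\sys_4(M_p;A)\ge\eps\vol(M_p)
$$
for all $p$ and all abelian groups $A$, and every closed minimal hypersurface of
$M_p$ has volume at least $\eps\vol(M_p)$.
\end{thm}

The choice of the level is explained by the next lemma. Let $K=\GL_4(\bZ_p)$,
and let $J\subset K$ be the stabilizer of $\bF_pe_1$. Then $J=K\cap wKw^{-1}$
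with $w=\operatorname{diag}(1,p,p,p)$.

\begin{lemma}\label{old}
Let $\Pi$ be a Speh representation as in \S\ref{JL}\,{\rm(b)}, and assume
$\Pi_p^J\ne0$. Then $\Pi_p$ has a $K$-fixed unit vector $\xi$. The space
$\Pi_p^J$ is spanned by $\xi$ and $\Pi_p(w)\xi$, and
$|\langle\Pi_p(w)\xi,\xi\rangle|\le1/2$.
\end{lemma}

\begin{proof}
Write $K_2=\GL_2(\bZ_p)$, and let $I\subset K_2$ be an Iwahori subgroup. The
parabolic subgroup of type $(2,2)$ has two orbits on the lines in $\bF_p^4$:
those inside the plane which it stabilizes, and those outside. In its
intersection with $K$, the stabilizers of such lines project onto $I\times K_2$
and $K_2\times I$ in the Levi factor. By the Iwasawa decomposition and Mackey's
formula, for smooth representations $\sigma_1,\sigma_2$ of $\GL_2(\bQ_p)$,
\begin{equation}\label{mackey}
(\sigma_1\times\sigma_2)^J\cong
\bigl(\sigma_1^I\otimes\sigma_2^{K_2}\bigr)\oplus
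\bigl(\sigma_1^{K_2}\otimes\sigma_2^I\bigr).
\end{equation}

Taking $J$-invariants is exact, and $\Pi_p$ is a quotient of
$\tau_p|\det|^{1/2}\times\tau_p|\det|^{-1/2}$. So \eqref{mackey} forces
$\tau_p^{K_2}\ne0$. By \S\ref{JL}\,(c) we then have
$\tau_p=\chi_1\times\chi_2$, with unramified characters satisfying
$p^{-1/2}<|\chi_i(p)|<p^{1/2}$. Therefore $\Pi_p$ is the Langlands quotient of
the unramified principal series with characters $\chi_i|\cdot|^{\pm1/2}$,
arranged in dominant order. This quotient is the spherical constituent.

The representation $(\chi_1\circ\det)\times(\chi_2\circ\det)$ is a subquotient
of the same principal series and has a $K$-fixed vector. Hence $\Pi_p$ is a
subquotient of it, and \eqref{mackey} gives $\dim\Pi_p^J\le2$.

The Satake parameters $\alpha_1,\dots,\alpha_4$ of $\Pi_p$ satisfy
$|\alpha_i|\le p$. The double coset of $pw^{-1}=\operatorname{diag}(p,1,1,1)$
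consists of $1+p+p^2+p^3$ cosets of $K$, and its Hecke eigenvalue is
$p^{3/2}\sum\alpha_i$. Since $\Pi_p$ is unitary,
$$
|\langle\Pi_p(w)\xi,\xi\rangle|
=\frac{p^{3/2}|\alpha_1+\cdots+\alpha_4|}{1+p+p^2+p^3}
\le\frac4{\sqrt p}\le\frac12.
$$
In particular the $J$-fixed vectors $\xi$ and $\Pi_p(w)\xi$ are independent, so
they span $\Pi_p^J$.
\end{proof}

\begin{prop}\label{realgap}
The family $\{M_p\}$ satisfies $(\mathrm G_s)$ with $s=15/17$.
\end{prop}

\begin{proof}
Let $U=(1+4\cO_2)\prod_{q\ne2}\cO_q^\times$, and let $U(p)$ be obtained from $U$
by replacing the factor $K$ at $p$ with $J$. Put
$$
Y_0=D^\times\bs D^\times(\bA)/\bR_{>0}\Sp(2)U,\qquad
Y_p=D^\times\bs D^\times(\bA)/\bR_{>0}\Sp(2)U(p).
$$
These are finite unions of closed hyperbolic $5$-manifolds, and $M_p$ is a
component of $Y_p$. Extending functions by zero, we see that it suffices to
prove \eqref{Gs} for $Y_p$.

We regard functions on $Y_0$ and $Y_p$ as elements of
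$L^2(D^\times\bR_{>0}\bs D^\times(\bA))$, taken with the invariant probability
measure. This space is an orthogonal sum of irreducible representations $\pi$.
Let $\pi$ be one which contributes to $E_s(Y_p)$, and let $\Pi$ correspond to it
by \S\ref{JL}\,(a).

We claim that $\Pi$ is not cuspidal. Suppose it is. Since
$\LJ(\Pi_\infty)\ne0$, the description in \S\ref{JL}\,(c) must involve two
blocks of size $2$. Hence
$$
\pi_\infty=\sigma_1'\Nrd^{x_1}\times\sigma_2'\Nrd^{x_2},\qquad
|x_i|\le\tfrac12-\tfrac1{17}.
$$
As $\pi_\infty$ has an $\Sp(2)$-fixed vector, each $\sigma_i'$ is trivial on the
unit quaternions. So $\pi_\infty=\Nrd^{z_1}\times\Nrd^{z_2}$ with
$\operatorname{Re}z_i=x_i$. The element
$\operatorname{diag}(e^{r/2},e^{-r/2})$ translates a geodesic by the distance
$r$, and the inducing character takes the value $e^{(z_1-z_2)r}$ on it. Thus the
Laplace eigenvalue is $4-(z_1-z_2)^2$. It is real, and
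$|x_1-x_2|\le15/17$, so it is at least $4-s^2$. This contradicts the choice of
$\pi$.

Hence $\Pi$ is a character or a Speh representation. In the first case $\pi_p$
is an unramified character, because $\det J=\bZ_p^\times$. In the second case
Lemma \ref{old} applies to $\pi_p\cong\Pi_p$. In both cases every $f\in\pi$
belonging to $E_s(Y_p)$ can be written as
$$
f=f_1+f_2(\cdot\,w),\qquad f_1,f_2\in E_s(Y_0),\qquad
\|f_1\|_2^2+\|f_2\|_2^2\le2\|f\|_2^2,
$$
with $f_1,f_2\in\pi$; in the first case take $f_2=0$. By orthogonality of the
different $\pi$, every $f\in E_s(Y_p)$ has such a decomposition.

The space $E_s(Y_0)$ is finite-dimensional and does not depend on $p$. So
$\|f_i\|_\infty\le C_0\|f_i\|_2$ with $C_0$ independent of $p$, and we conclude
that $\|f\|_\infty\le2C_0\|f\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Here $m=5$ and $\rho=2$, and
$$
\rho+s=2+\tfrac{15}{17}<3=m-2.
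$$
Thus Theorem \ref{main} applies with $k=1$, by Proposition \ref{realgap}. By
strong approximation at $2$ and $p$, reduction modulo $8$ maps $\Gamma_p$ onto
the additive group $\mathfrak{sl}_4(\bF_2)$. Therefore
$H_4(M_p;\bZ/2)\cong H^1(M_p;\bZ/2)\ne0$.
\end{proof}

\section{Cosystolic expansion of complex hyperbolic manifolds}

Let $n+1\ge5$ be prime. Fix a torsion-free congruence subgroup $\Gamma_0$ as in
\S\ref{ball}, and let $\cM$ be the family of all congruence covers of
$M_0=\Gamma_0\bs X$.

\begin{thm}\label{complex}
The conclusions of Theorem \ref{main} hold for $\cM$ with $k=n-3$. Thus $\cM$ is
a cosystolic expander in every degree $j\le n-4$, uniformly over all abelian
groups $A$, and
$$
\sys_{2n-j}(M;A)\ge\eps\vol(M)\qquad\text{for $M\in\cM$, $1\le j\le n-3$}.
$$
If $n\ge6$, then $\cM$ is also a cosystolic expander in degree one uniformly
over all groups, in the sense of Theorem \ref{main}\,{\rm(iii)}.
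\end{thm}

\begin{proof}
Here $m=2n$ and $\rho=n$. By \eqref{ballgap}, $E_1(M)$ consists of the
constants, so $(\mathrm G_1)$ holds with $L=1$. For $k=n-3$ we have
$\rho+1=n+1<n+2=m-k-1$. Hence Theorem \ref{main} applies.
\end{proof}

The systolic bound is not vacuous for even $j$, since the powers of the K\"ahler
class give $H_{2n-j}(M;\bZ/2)\ne0$. As $n+1$ runs through the primes, we obtain
bounded degree cosystolic expanders of every dimension. In each dimension they
cover a fixed complex whose fundamental group is word hyperbolic and has the
Haagerup property.

\section{Concluding remarks}

\subsection{Overlap and systolic freedom}
By the theorem of Dotterrer, Kaufman and Wagner \cite{DKW}, the $(n-3)$-skeleta
of the large covers in Theorem \ref{complex} have the topological overlap
property for maps to $\bR^{n-3}$. For principal congruence covers,
$\sys_2(M;\bZ/2)$ is at least a positive power of the volume, by \cite{BW}.
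Hence, for $n\ge6$,
$$
\sys_2(M;\bZ/2)\,\sys_{2n-2}(M;\bZ/2)\ge\vol(M)^{1+\beta}
$$
for some $\beta>0$ and all large such covers. This is the argument by which
power-law systolic freedom is obtained for octonionic manifolds in \cite{FL}.

\subsection{The spectral input}
Theorems \ref{main} and \ref{real} are independent of Theorem \ref{BCthm}. The
proof of Theorem \ref{complex} uses only the inequality \eqref{ballgap}. Any
bound $\lambda_1\ge n^2-s^2$ for a family of covers of a closed ball quotient
gives the conclusions of Theorem \ref{main} for $1\le k<n-s-1$.

In the real case with $k=1$, the threshold $m-2$ is the exceptional eigenvalue
of \cite{BLS}. It arises from totally geodesic hypersurfaces, whose lifts to
principal congruence covers have negligible relative volume. This is why the
level in \S4 has to be chosen with care.

\subsection{What is not proved}
Our real hyperbolic examples have dimension five, and for them we only reach
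$k=1$. We obtain linear cosystoles and the expansion of $1$-cochains of small
weight. We do not obtain the inequality of Theorem \ref{main}\,(ii) for all
$1$-cochains, which by our method would require $k=2$. We do not know whether
real hyperbolic manifolds of other dimensions $m\ge3$ can have linear mod $2$
systole in codimension one.

\end{document}
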